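\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exp}{Exp}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Symmetric rational functions and Kac's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary proof that the Kac polynomials of every finite quiver have nonnegative coefficients. Apart from Hua's counting formula, it uses only basic algebra of polynomial rings. We write down a space of rational functions whose Hilbert series is Hua's generating function, and show directly that it is a symmetric algebra. Each Kac polynomial is thereby identified with the Hilbert series of an explicit quotient of a ring of symmetric polynomials.
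\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a finite quiver $Q$, in which loops and multiple arrows are allowed. Kac \cite{Kac} showed that the number of isomorphism classes of absolutely indecomposable representations of $Q$ over $\mathbb{F}_q$ with a given dimension vector $\gamma$ is a polynomial $A_\gamma(q)$, and predicted that its coefficients are nonnegative. Crawley-Boevey and Van den Bergh \cite{CBVdB} confirmed this for indivisible $\gamma$, and Mozgovoy \cite{Moz} for quivers with a loop at every vertex. The general case is due to Hausel, Letellier and Rodriguez-Villegas \cite{HLRV}, who used Weyl group actions on the cohomology of quiver varieties. Davison \cite{Dav} gave another proof, using vanishing cycles and the cohomological integrality theorem of \cite{DM}, and Dobrovolska, Ginzburg and Travkin \cite{DGT} gave a third, using perverse sheaves over finite fields. All three proofs find the coefficients in cohomology groups and depend on the theory of weights. In this paper we prove the general case with no geometry or cohomology.

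The only result about quivers that we import is Hua's formula \cite{Hua}, an elementary count which also underlies \cite{HLRV} and \cite{Dav}. It expresses
\begin{equation}\label{intro}
\Exp\Big(\sum_{\gamma\neq0}\frac{tA_\gamma(t^{-1})}{1-t}\,z^\gamma\Big)
\end{equation}
as an explicit sum over multipartitions, where $\Exp$ is the plethystic exponential. The coefficients of this sum are visibly nonnegative, but the inverse of $\Exp$ does not preserve nonnegativity. As in \cite{Efi} and \cite{Dav}, we therefore look for a graded vector space $\HH$ with Hilbert series (\ref{intro}) that is a symmetric algebra, on a space of generators which is free over a polynomial ring in one variable.

In Section \ref{functions} we build $\HH$ from rational functions $\Delta_P$, one for each set partition $P$ of the variables. In Section \ref{freeness} we filter by the number of blocks of $P$. Multiplication by a single polynomial isolates the contribution of $P$ to any linear relation, and it follows that $\HH$ is a symmetric algebra. In Section \ref{kac} we compute the Hilbert series of $\HH$ by setting variables equal to one another, and obtain Hua's sum. Comparing the two results gives
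\[
A_\gamma(q)=\sum_{d\geq0}\dim(E_{\gamma,d})\,q^{1-\chi(\gamma,\gamma)-d},
\]
where $\chi$ is the Euler form and $E_\gamma$ is a graded quotient of a ring of translation invariant symmetric polynomials.

The closest earlier work is that of Jindal and Negu\c{t} \cite{JN} and of Muthiah and Weekes \cite{MW}, who describe the loop-nilpotent cohomological Hall algebra and a limit of quantized zastavas, respectively, as shuffle algebras. Up to normalisation, our functions are products of the generators in \cite[Thm.~2.4]{JN}, with $\hbar=0$ and all arrow parameters equal. Hua's sum appears as a Hilbert series in \cite{MW}. The paper \cite{JN} expresses the coefficients of $A_\gamma$ as dimensions of spaces of polynomials, but does so through BPS Lie algebras, and hence through the integrality theorem. The specialisation method of Section \ref{kac} is not new: it goes back to Feigin and Stoyanovsky \cite{FS}, and a version of it is used in \cite{JN}. What we add is the direct argument of Section \ref{freeness}, which takes the place of the integrality theorem. Its statement, and the device of splitting off the mean of the variables, are modelled on Efimov's theorem for symmetric quivers \cite{Efi}. The idea of separating variables into clusters is familiar from factorization structures and vertex algebras, which have been applied to quivers in \cite{DGT,DoM,DH}. None of the results mentioned in this paragraph is used in our proofs.

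\section{Rational functions attached to a quiver}\label{functions}

Write $Q_0$ for the set of vertices of $Q$ and $n_{ij}$ for the number of arrows from $i$ to $j$. The Euler form on $\NN^{Q_0}$ is
\[
\chi(\gamma,\gamma')=\sum_i\gamma_i\gamma'_i-\sum_{i,j}n_{ij}\gamma_i\gamma'_j.
\]
Vector spaces are over $\QQ$, and for a graded vector space $U$ we put $\Hilb(U)=\sum_d\dim(U_d)t^d$. All our graded spaces are bounded below and finite-dimensional in each degree. We use freely that taking invariants under a finite group is exact.

A \emph{coloured set} is a finite set $I$ with a map to $Q_0$, the \emph{colour}. Its dimension vector records the number of elements of each colour, and $\Sigma_I$ denotes its group of colour-preserving permutations. For $a,b\in I$, let $e_{ab}$ be $1$ if $a$ and $b$ have the same colour and $0$ otherwise, and let $n_{ab}$ be the number of arrows from the colour of $a$ to the colour of $b$. Let
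\[
R_I=\QQ[\eps][x_a: a\in I],
\]
with $\eps$ and all $x_a$ in degree $1$. In the fraction field of $R_I$ we define
\[
\zeta_{ab}=\frac{(x_a-x_b)^{e_{ab}}}{(x_a-x_b+\eps)^{n_{ab}}}\quad(a\neq b),\qquad \zeta_{aa}=\eps^{1-n_{aa}}.
\]
In both cases $\zeta_{ab}$ is homogeneous of degree $e_{ab}-n_{ab}$.

A \emph{set partition} $P$ of $I$ is a division of $I$ into disjoint nonempty blocks, and $|P|$ is the number of blocks. For a subset $B\subset I$ and a set partition $P$ we put
\[
\Delta_B=\prod_{(a,b)\in B\times B}\zeta_{ab},\qquad \Delta_P=\prod_{B\in P}\Delta_B.
\]
If $I$ has dimension vector $\gamma$, then $\Delta_I$ has degree $\chi(\gamma,\gamma)$.

\begin{definition}
For a coloured set $I$ of dimension vector $\gamma$, let
\[
V_I=\sum_P R_I\Delta_P,\qquad \HH_\gamma=(V_I/\eps V_I)^{\Sigma_I},
\]
where $P$ runs over all set partitions of $I$. In particular $\HH_0=\QQ$. If $I$ is nonempty, let
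\[
W_I=\eps V_I+\sum_{|P|\geq2}R_I\Delta_P,\qquad N_I=V_I/W_I,\qquad N_\gamma=N_I^{\Sigma_I}.
\]
\end{definition}

The elements of $V_I$ have the $\Sigma_I$-invariant common denominator
\[
D_I=\prod_{(a,b)\in I\times I}(x_a-x_b+\eps)^{n_{ab}},
\]
that is, $D_IV_I\subset R_I$.

The module $N_I$ is generated by $\Delta_I$ and is annihilated by $\eps$. So, after a shift in degree, it is the quotient of $\QQ[x_a:a\in I]$ by the homogeneous ideal
\[
J_I=\{f\in\QQ[x_a:a\in I]: f\Delta_I\in W_I\}.
\]
Let $T_I$ be the $\QQ$-algebra generated by the differences $x_a-x_b$, and let $u_I$ be the mean of the $x_a$, so that $\QQ[x_a:a\in I]=T_I[u_I]$. We define
\[
E_I=T_I/(J_I\cap T_I),\qquad E_\gamma=E_I^{\Sigma_I}.
\]

\begin{lemma}\label{translation}
Multiplication by $\Delta_I$ induces an isomorphism $E_I[u_I]\cong N_I$. Consequently
\begin{equation}\label{hilbN}
\Hilb(N_\gamma)=\frac{t^{\chi(\gamma,\gamma)}}{1-t}\Hilb(E_\gamma).
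\end{equation}
\end{lemma}

\begin{proof}
The derivation $\partial=\sum_a\partial/\partial x_a$ annihilates $\eps$ and every $\Delta_P$, so it preserves $W_I$ and $J_I$. On $T_I[u_I]$ it acts as $\partial/\partial u_I$. If $f=\sum_{k\leq m}f_ku_I^k$ lies in $J_I$, with $f_k\in T_I$, then $f_m=\partial^mf/m!$ lies in $J_I$, and by induction on $m$ so does every $f_k$. Hence $J_I=(J_I\cap T_I)[u_I]$, which is the first claim. The second follows because $\Sigma_I$ fixes $u_I$ and $\Delta_I$.
\end{proof}

\begin{example}\label{loops}
Let $Q$ have one vertex and $g$ loops, let $I=\{1,2\}$, and put $v=x_1-x_2$. If $P$ is the set partition into singletons, then
\[
\Delta_I=-v^2(\eps^2-v^2)^{-g}\Delta_P.
\]
So $f\in J_I$ if and only if $f$ is congruent modulo $\eps$ to a multiple of $(\eps^2-v^2)^g$. Thus $E_I=\QQ[v]/(v^{2g})$, and $E_2$ has basis $1,v^2,\ldots,v^{2g-2}$. Notice the role of $\eps$: it prevents the denominators contributed by loops from cancelling against the numerator.
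\end{example}

\section{Freeness}\label{freeness}

Let $I$ be a nonempty coloured set. Write $P'\preceq P$ if the set partition $P'$ refines $P$, and $P'\prec P$ if in addition $P'\neq P$. Define
\[
V_P=\sum_{P'\preceq P}R_I\Delta_{P'},\qquad W_P=\eps V_P+\sum_{P'\prec P}R_I\Delta_{P'},\qquad N_P=V_P/W_P.
\]
We also put
\[
\Theta_P=\prod_{(a,b)}(x_a-x_b+\eps)^{n_{ab}},
\]
where the product is over the ordered pairs $(a,b)$ lying in different blocks of $P$.

\begin{lemma}\label{blocks}
Multiplication of functions induces an isomorphism of $R_I$-modules $\bigotimes_{B\in P}N_B\cong N_P$. The element $\Theta_P$ acts injectively on $N_P$.
\end{lemma}

\begin{proof}
First take tensor products over $\QQ[\eps]$. A refinement of $P$ is a choice of set partition of each block, so the multiplication map $\bigotimes_BV_B\to V_P$ is onto. Its product with $\prod_BD_B$ is the map $\bigotimes_BV_B\to\bigotimes_BR_B=R_I$ obtained by tensoring the injections $D_B\colon V_B\to R_B$. All these modules are torsion-free, hence flat, over $\QQ[\eps]$, so this map is injective. Therefore $\bigotimes_BV_B\cong V_P$.

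Under this isomorphism, $W_P$ is the sum over $B\in P$ of the submodules $W_B\otimes\bigotimes_{B'\neq B}V_{B'}$. So $N_P\cong\bigotimes_BN_B$. As $\eps$ annihilates each $N_B$, this last tensor product may be taken over $\QQ$.

By Lemma \ref{translation} we can now identify $N_P$ with the polynomial ring in the variables $u_B$, for $B\in P$, over the ring $\bigotimes_BE_B$. If $a\in B$ and $b\in B'\neq B$, then $x_a-x_b+\eps$ acts as $u_B-u_{B'}+c$ for some $c\in\bigotimes_BE_B$. This is monic as a polynomial in $u_B$, so multiplication by it is injective. The same then holds for $\Theta_P$.
\end{proof}

We filter $V_I$ by the submodules
\[
F_k=\eps V_I+\sum_{|P|\geq k}R_I\Delta_P,
\]
so that $V_I=F_1\supset F_2\supset\cdots\supset F_{|I|+1}=\eps V_I$.

\begin{proposition}\label{graded}
For each $k\geq1$, the inclusions $V_P\subset F_k$ induce an isomorphism
\[
\bigoplus_{|P|=k}N_P\longrightarrow F_k/F_{k+1}.
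\]
\end{proposition}

\begin{proof}
A strict refinement of $P$ has more blocks than $P$. So if $|P|=k$ then $V_P\subset F_k$ and $W_P\subset F_{k+1}$, and the map is well defined. It is clearly onto.

Fix $P$ with $|P|=k$. For any set partition $P'$, let $P\wedge P'$ be the set partition formed by the nonempty intersections of a block of $P$ with a block of $P'$. The ratio $\Delta_{P'}/\Delta_{P\wedge P'}$ is the product of the $\zeta_{ab}$ over the pairs $(a,b)$ lying in the same block of $P'$ but in different blocks of $P$. Its denominator divides $\Theta_P$, so
\begin{equation}\label{key}
\Theta_P\,\Delta_{P'}\in R_I\,\Delta_{P\wedge P'}.
\end{equation}
In particular $\Theta_P\cdot\eps V_I\subset\eps V_P\subset W_P$. If $P'\neq P$ and $|P'|\geq k$, then $P$ does not refine $P'$, so $P\wedge P'\prec P$, and (\ref{key}) gives $\Theta_P\Delta_{P'}\in W_P$. We conclude that multiplication by $\Theta_P$ sends $F_{k+1}$ into $W_P$, and also sends $V_{P'}$ into $W_P$ for every $P'\neq P$ with $k$ blocks.

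Now suppose that $\sum_{|P'|=k}v_{P'}\in F_{k+1}$, with $v_{P'}\in V_{P'}$. Multiplying by $\Theta_P$ gives $\Theta_Pv_P\in W_P$, and then $v_P\in W_P$ by Lemma \ref{blocks}. Since $P$ was arbitrary, the map is injective.
\end{proof}

\begin{theorem}\label{free}
There is an isomorphism of $(\NN^{Q_0}\times\mathbb{Z})$-graded vector spaces
\[
\bigoplus_{\gamma}\HH_\gamma\cong\Sym\Big(\bigoplus_{\gamma\neq0}N_\gamma\Big),
\]
where $\Sym$ is the ordinary symmetric algebra, with no sign rule.
\end{theorem}

\begin{proof}
Let $I$ have dimension vector $\gamma\neq0$. The $F_k$ are graded and $\Sigma_I$-stable, so Proposition \ref{graded} and Lemma \ref{blocks} give
\[
\HH_\gamma\cong\Big(\bigoplus_P\bigotimes_{B\in P}N_B\Big)^{\Sigma_I}.
\]
The $\Sigma_I$-orbit of $P$ is determined by the numbers $m_\beta$ of blocks of each dimension vector $\beta\neq0$, and these are subject only to $\sum_\beta m_\beta\beta=\gamma$. The stabiliser of $P$ is an extension of $\prod_\beta S_{m_\beta}$ by $\prod_{B\in P}\Sigma_B$. It permutes the tensor factors without signs, because the isomorphism of Lemma \ref{blocks} is multiplication of functions. The orbit of $P$ therefore contributes $\bigotimes_\beta\Sym^{m_\beta}(N_\beta)$ to the invariants. Summing over the orbits proves the theorem.
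\end{proof}

\section{Kac polynomials}\label{kac}

A \emph{multipartition} $\lambda=(\lambda^i)_{i\in Q_0}$ is a tuple of integer partitions. We let $\PP(\gamma)$ be the set of those for which each $\lambda^i$ has size $\gamma_i$. We picture $\lambda$ as a tuple of Young diagrams, with the longest rows at the top, and give the colour $i$ to the rows and boxes of $\lambda^i$. The rows form a coloured set $Y=Y(\lambda)$. Write $\lambda_r$ for the length of $r\in Y$, and $m_{i,k}$ for the number of rows of colour $i$ and length $k$. Put
\[
\langle\lambda\rangle=\sum_{r,s\in Y}(e_{rs}-n_{rs})\min(\lambda_r,\lambda_s),\qquad
(t)_\lambda=\prod_{i,k}(1-t)(1-t^2)\cdots(1-t^{m_{i,k}}).
\]

Let $z=(z_i)_{i\in Q_0}$. For $f(t,z)\in\QQ((t))[[z]]$ with $f(t,0)=0$, define
\[
\Exp(f)=\exp\Big(\sum_{k\geq1}f(t^k,z^k)/k\Big).
\]
This operation is injective, and it sends the Hilbert series of a graded vector space to that of its symmetric algebra. Hua's formula, in the variable $t=q^{-1}$, reads as follows.

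\begin{theorem}[{\cite[Thm.~4.9]{Hua}}]\label{hua}
For every finite quiver,
\[
\sum_{\gamma}\sum_{\lambda\in\PP(\gamma)}\frac{t^{\langle\lambda\rangle}}{(t)_\lambda}\,z^\gamma
=\Exp\Big(\sum_{\gamma\neq0}\frac{tA_\gamma(t^{-1})}{1-t}\,z^\gamma\Big).
\]
\end{theorem}

Both sides count representations over $\mathbb{F}_q$ equipped with a nilpotent endomorphism, each such pair being weighted by the inverse of the order of its automorphism group. The left side sorts the pairs by Jordan type. The right side comes from the Krull--Schmidt theorem and Galois descent.

It remains to show that the left side is the Hilbert series of $\bigoplus_\gamma\HH_\gamma$. Fix a coloured set $I$ of dimension vector $\gamma\neq0$. For each $\lambda\in\PP(\gamma)$, identify $I$ with the set of boxes of $\lambda$, respecting colours. Denote the variables of $R_Y$ by $y_r$, and let $\phi_\lambda$ be the substitution that fixes $\eps$ and replaces $x_a$ by $y_r$ whenever the box $a$ lies in the row $r$. Since $\phi_\lambda(D_I)\neq0$, this substitution is defined on $V_I$. Its restriction to $\Sigma_I$-invariants does not depend on the chosen identification, and takes values invariant under the group $\Sigma_\lambda=\prod_{i,k}S_{m_{i,k}}$ of permutations of rows that preserve colour and length.

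If some block of $P$ contains two boxes $a,b$ of the same row, then $\phi_\lambda(\zeta_{ab})=0$, and so $\phi_\lambda(\Delta_P)=0$. Otherwise
\begin{equation}\label{special}
\phi_\lambda(\Delta_P)=\prod_{r,s\in Y}\zeta_{rs}^{\,p_{rs}},\qquad p_{rr}=\lambda_r,\quad 0\leq p_{rs}\leq\min(\lambda_r,\lambda_s),
\end{equation}
where $p_{rs}$ is the number of blocks meeting both $r$ and $s$. The upper bounds are all attained by the set partition $C$ into \emph{columns} $C_1,C_2,\ldots$, where $C_k$ consists of the $k$th boxes of all rows, of all colours, of length at least $k$. We write
\[
G_\lambda=\phi_\lambda(\Delta_C)=\prod_{r,s\in Y}\zeta_{rs}^{\min(\lambda_r,\lambda_s)}.
\]
This function is nonzero, $\Sigma_\lambda$-invariant and of degree $\langle\lambda\rangle$.

Choose an order on $Q_0$. We order $\PP(\gamma)$ totally by declaring $\mu>\lambda$ if $\mu^i$ is lexicographically greater than $\lambda^i$ at the first vertex $i$ where they differ. Let
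\[
K_\lambda=\{f\in V_I^{\Sigma_I}:\phi_\mu(f)=0\text{ for all }\mu>\lambda\}.
\]

\begin{lemma}\label{image}
We have $\phi_\lambda(K_\lambda)=G_\lambda\cdot R_Y^{\Sigma_\lambda}$.
\end{lemma}

\begin{proof}
We first show that the left side is contained in the right. Let $f\in K_\lambda$. By (\ref{special}) there is a polynomial $g\in R_Y$ with
\[
\phi_\lambda(f)=g\prod_r\zeta_{rr}^{\lambda_r}\prod_{r\neq s}(y_r-y_s+\eps)^{-n_{rs}\min(\lambda_r,\lambda_s)}.
\]
It suffices to prove that $(y_r-y_s)^{2\lambda_s}$ divides $g$ whenever $r$ lies above $s$ in the same diagram $\lambda^i$. Indeed, $\phi_\lambda(f)/G_\lambda$ is then a polynomial, and it is $\Sigma_\lambda$-invariant. Consider the $\Sigma_I$-invariant polynomial $F=D_If$. Its image $\phi_\lambda(F)$ is $g$ times integer powers of $\eps$ and of linear forms involving $\eps$, so we may prove the divisibility for $\phi_\lambda(F)$ instead.

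Let $F'$ be obtained from $F$ by making the substitution $\phi_\lambda$ in all rows except the rows of $\lambda^i$ below $r$. Let $a$ be a box of $s$. Setting $x_a=y_r$ in $F'$ gives $\phi_\mu(F)$, up to renaming variables, where $\mu$ is formed by moving $a$ into $r$, breaking the other boxes below $r$ into rows of length one, and sorting the rows. Since $\mu>\lambda$, the result is zero.

This zero is automatically double. For if $h(w_0,\ldots,w_m)$ is a symmetric polynomial with $h(y,\ldots,y)=0$, then differentiating in $y$ gives
\[
(m+1)\frac{\partial h}{\partial w_0}(y,\ldots,y)=0.
\]
Applying this to the variables indexed by $a$ and the boxes of $r$, we see that $(x_a-y_r)^2$ divides $F'$. These factors are pairwise coprime as $a$ runs through $s$, so their product divides $F'$. Completing the substitution shows that $(y_s-y_r)^{2\lambda_s}$ divides $\phi_\lambda(F)$.

For the opposite inclusion, let $g\in R_Y^{\Sigma_\lambda}$. This ring is generated over $\QQ[\eps]$ by the power sums $\sum y_r^m$ taken over the rows of a given colour $i$ and length $k$. Such a power sum is the image under $\phi_\lambda$ of
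\[
\sum_{a\in C_k\text{ of colour }i}x_a^m-\sum_{a\in C_{k+1}\text{ of colour }i}x_a^m.
\]
So $g=\phi_\lambda(\tilde g)$ for some $\tilde g\in R_I$ invariant under $\prod_k\Sigma_{C_k}$. Put
\[
f=\sum_{\sigma\in\Sigma_I}\sigma(\tilde g\Delta_C)\in V_I^{\Sigma_I}.
\]

We evaluate $\phi_\mu(f)$, for $\mu\geq\lambda$, by the classical argument for Young symmetrizers. Suppose that the term indexed by $\sigma$ is not killed by $\phi_\mu$. Then each $\sigma(C_k)$ meets each row of $\mu$ at most once. If $C_k$ has $c_{i,k}$ boxes of colour $i$, it follows that the top $j$ rows of $\mu^i$ contain at most $\min(j,c_{i,k})$ elements of $\sigma(C_k)$. Summing over $k$ gives
\[
\mu^i_1+\cdots+\mu^i_j\leq\sum_k\min(j,c_{i,k})=\lambda^i_1+\cdots+\lambda^i_j
\]
for all $i$ and $j$. As $\mu\geq\lambda$, this forces $\mu=\lambda$, with equality in every one of these bounds. In particular $f\in K_\lambda$.

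Equality for $j=c_{i,k}$ says that $\sigma(C_k)$ meets the same rows as $C_k$. Let $\rho$ be the permutation sending the $k$th box of each row $r$ to the unique element of $r\cap\sigma(C_k)$. Then $\rho$ preserves each row, and $\rho^{-1}\sigma$ preserves each column. So $\phi_\lambda\circ\rho=\phi_\lambda$, and $\rho^{-1}\sigma$ fixes $\tilde g\Delta_C$. Every nonzero term of $\phi_\lambda(f)$ therefore equals $\phi_\lambda(\tilde g\Delta_C)=gG_\lambda$, which is the term for $\sigma=1$. Hence $\phi_\lambda(f)$ is a positive integer multiple of $gG_\lambda$.
\end{proof}

\begin{proposition}\label{hilbH}
For every $\gamma$,
\[
\Hilb(\HH_\gamma)=\sum_{\lambda\in\PP(\gamma)}\frac{t^{\langle\lambda\rangle}}{(t)_\lambda}.
\]
\end{proposition}

\begin{proof}
Both sides are $1$ for $\gamma=0$, so let $\gamma\neq0$. The $K_\lambda$ form an increasing filtration by graded subspaces, whose last term is $V_I^{\Sigma_I}$. The kernel of $\phi_\lambda$ on $K_\lambda$ is the preceding term. For the least $\lambda$ this kernel is zero, since all rows have length one and $\phi_\lambda$ only renames variables. By Lemma \ref{image}, the successive quotients are the spaces $G_\lambda\cdot R_Y^{\Sigma_\lambda}$, with Hilbert series $t^{\langle\lambda\rangle}/\big((1-t)(t)_\lambda\big)$. Finally $\HH_\gamma=V_I^{\Sigma_I}/\eps V_I^{\Sigma_I}$, and $\eps$ acts injectively, so passing to $\HH_\gamma$ multiplies the Hilbert series by $1-t$.
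\end{proof}

We can now deduce the theorem of Hausel, Letellier and Rodriguez-Villegas.

\begin{theorem}\label{main}
For every finite quiver $Q$ and every nonzero $\gamma\in\NN^{Q_0}$,
\[
A_\gamma(q)=\sum_{d\geq0}\dim(E_{\gamma,d})\,q^{1-\chi(\gamma,\gamma)-d}.
\]
In particular, the coefficients of $A_\gamma(q)$ are nonnegative integers.
\end{theorem}

\begin{proof}
By Theorem \ref{hua}, Proposition \ref{hilbH} and Theorem \ref{free},
\[
\Exp\Big(\sum_{\gamma\neq0}\frac{tA_\gamma(t^{-1})}{1-t}\,z^\gamma\Big)
=\sum_\gamma\Hilb(\HH_\gamma)z^\gamma
=\Exp\Big(\sum_{\gamma\neq0}\Hilb(N_\gamma)z^\gamma\Big).
\]
Since $\Exp$ is injective, (\ref{hilbN}) gives $tA_\gamma(t^{-1})=t^{\chi(\gamma,\gamma)}\Hilb(E_\gamma)$. Now put $t=q^{-1}$.
\end{proof}

\begin{remark}
The graded ring $E_\gamma$ is either zero or has $E_{\gamma,0}=\QQ$. So Theorem \ref{main} contains Kac's result \cite{Kac} that a nonzero $A_\gamma(q)$ is monic of degree $1-\chi(\gamma,\gamma)$. This is explained here by the fact that $N_I$ is a cyclic module. A geometric statement of the same kind is the tautological generation theorem of Davison and Hennecart \cite{DH}.
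\end{remark}

\begin{remark}
For the quiver of Example \ref{loops} we have $\chi(2,2)=4-4g$, and for $g\geq1$ Theorem \ref{main} returns the known value
\[
A_2(q)=q^{4g-3}+q^{4g-5}+\cdots+q^{2g-1}.
\]
\end{remark}

\end{document}
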